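\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,mathrsfs,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathscr{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[The dynamical transition of spherical spin glasses]{On the mode-coupling exponents and dynamical transition of multi-species spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equilibrium Langevin dynamics of a spherical spin glass freezes at an inverse-temperature $\beta_d$ in the replica symmetric phase. Since the 1980s, mode-coupling theory has predicted that this transition is governed by two exponents $a$ and $b$ which solve $\Gamma(1-a)^2/\Gamma(1-2a)=\Gamma(1+b)^2/\Gamma(1+2b)=\Lambda$, for an explicit constant $\Lambda$. We prove these predictions for multi-species spherical mixed $p$-spin models without external field, with no convexity assumption. We obtain the decay of the correlation at $\beta_d$, the two scaling limits near $\beta_d$, the von Schweidler law, and the divergence of the relaxation time with exponent $\gamma=\frac1{2a}+\frac1{2b}$. For every pure model of degree at least three, $\gamma\approx1.765$.
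\end{abstract}

\maketitle

\section{Introduction}

Throughout the replica symmetric (RS) phase $\beta\le\beta_c$ of a spin glass with no external field, the limiting free energy is a quadratic function of $\beta$. The dynamics is much less regular. At an inverse-temperature $\beta_d\le\beta_c$, the time that the system needs in order to forget its initial state diverges. This dynamical transition is a main reason why spherical spin glasses are used as models of supercooled liquids.

For multi-species spherical models the static picture is now well developed. Subag \cite{Subag} determined when the second moment method reaches $\beta_c$, in terms of the singularity of a Hessian matrix at zero overlap. Bates and Sohn \cite{BS} computed the free energy for convex mixtures, and Chen and Mourrat \cite{CM} for all mixtures. Here we ask how the dynamics slows down at $\beta_d$. The answer predicted by mode-coupling theory \cite{Gotze85,GotzeBook} involves exponents which vary continuously with the model. We prove that it is correct. The transition occurs where an analogue of Subag's matrix, taken at the plateau of the correlation, is singular, and the exponents are determined by the next term in the expansion.

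\subsection{Definition of the model}

Fix a finite set $\Sp$ of species and partitions $\{1,\dots,N\}=\bigcup_{s\in\Sp}I_s$, with $N_s:=|I_s|$ and $N_s/N\to\lambda_s>0$. Define the overlap vector by $R_s(\bs,\bs')=N_s^{-1}\sum_{i\in I_s}\sigma_i\sigma_i'$. The configuration space is the product of spheres $S_N=\{\bs:R_s(\bs,\bs)=1\ \forall s\}$, with its uniform probability measure $d\bs$.

The \emph{mixture} $\xi$ is a non-zero polynomial on $\R^\Sp$ with non-negative coefficients and no terms of degree less than two. The \emph{Hamiltonian} is the centered Gaussian polynomial on $\R^N$ with
\[
\E H_N(\bs)H_N(\bs')=N\xi(R(\bs,\bs')).
\]
Set $Z_{N,\beta}=\int e^{\beta H_N}d\bs$ and $F_{N,\beta}=\frac1N\log Z_{N,\beta}$. Then $\E F_{N,\beta}\to\frac12\beta^2\xi(1)$ if and only if $\beta\le\beta_c$, see \cite{Subag}. The \emph{equilibrium Langevin dynamics} $(\bs_t)_{t\ge0}$ is the diffusion on $S_N$ with generator $\mathcal L=\Delta+\beta\nabla H_N\cdot\nabla$, started from the Gibbs measure $Z_{N,\beta}^{-1}e^{\beta H_N}d\bs$. Given $H_N$, it is stationary and reversible.

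We write $\xi_s=\lambda_s^{-1}\partial_s\xi$ and $(F*G)(t)=\int_0^tF(t-u)G(u)du$. Inequalities between vectors, and their absolute values, are coordinatewise.

\subsection{The mode-coupling equation}

The large $N$ limit of the dynamics is described by the system
\begin{equation}\label{eq:MCT}
\dot c_s(t)+c_s(t)+\beta^2\int_0^t\xi_s(c(t-u))\,\dot c_s(u)\,du=0,\qquad c_s(0)=1,\quad s\in\Sp.
\end{equation}
Define
\[
V^\beta_s(x)=x_s-(1-x_s)\beta^2\xi_s(x),\qquad
\beta_d=\inf\big\{\beta\ge0:V^\beta\text{ has a zero in }[0,1)^\Sp\setminus\{0\}\big\}.
\]

\begin{thm}\label{thm:limit}
For any $\beta\ge0$, \eqref{eq:MCT} has a unique solution $c^\beta$. It is continuous in $\beta$, uniformly on bounded time intervals. Its coordinates are completely monotone, and $c^\beta(\infty)$ is the largest zero of $V^\beta$ in $[0,1)^\Sp$. Moreover $\beta_d\le\beta_c$, and for $\beta\le\beta_c$ and $T>0$,
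\[
\max_{s\in\Sp}\sup_{t\le T}\big|R_s(\bs_0,\bs_t)-c_s^\beta(t)\big|\longrightarrow0\quad\text{in probability as }N\to\infty.
\]
\end{thm}

Much of Theorem \ref{thm:limit} is known. Equation \eqref{eq:MCT} originates in the theory of liquids \cite{BGS,Leut}, and was found for $p$-spin models in \cite{KT,CHS}. For one species, the limiting dynamics was derived rigorously by Ben Arous, Dembo and Guionnet \cite{BDG} for initial conditions independent of the disorder, and by Dembo and Subag \cite{DS} for Gibbs initial conditions. Dembo, Guionnet and Mazza \cite{DGM} studied \eqref{eq:MCT} for one species and its relation to the high-temperature dynamics. Complete monotonicity and the description of $c^\beta(\infty)$ are due to G\"otze and Sj\"ogren \cite{GS95}. We include a proof since we need the multi-species case.

The behavior of \eqref{eq:MCT} near $\beta_d$ was predicted by G\"otze \cite{Gotze85} using formal matched expansions, see also \cite{Leut,CHS,GotzeBook}. The logarithmic laws at degenerate transitions were predicted in \cite{GS89}. To our knowledge these laws have not been proved, apart from explicitly solvable cases such as the quadratic mixture. They are the subject of this paper.

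\subsection{Main results}

Let $q=c^{\beta_d}(\infty)$. We make the assumption
\begin{equation}\tag{C}\label{C}
\text{the graph on $\Sp$ with edges $\{s,s'\}$ for which $\partial_s\partial_{s'}\xi(q)>0$ is connected.}
\end{equation}
It always holds if $|\Sp|=1$. Under \eqref{C}, we show in Lemma \ref{lem:curve} that either $q=0$ (a \emph{continuous} transition) or $q_s>0$ for all $s$ (a \emph{discontinuous} transition). We also show that the kernel of
\begin{equation}\label{eq:M}
\beta_d^2\nabla^2\xi(q)-\diag\big(\lambda_s/(1-q_s)^2\big)
\end{equation}
is spanned by a vector $h$ with positive entries. Normalize it by $\sum_s\lambda_sh_s^3/(1-q_s)^3=1$, and set
\[
\Lambda=\tfrac12\beta_d^2\,\nabla^3\xi(q)[h,h,h].
\]
By the same lemma $\Lambda\in[0,1]$, and $\Lambda>0$ if $q\ne0$. For $\Lambda<1$ define $a\in(0,\frac12]$ and, if $q\neq0$, also $b>0$, as the unique solutions of
\begin{equation}\label{eq:ab}
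\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\Lambda=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)}.
\end{equation}
Our first result gives the decay at the transition for every model which satisfies \eqref{C}.

\begin{thm}\label{thm:crit}
Assume \eqref{C}. If $\Lambda<1$, there is $t_0>0$ such that
\[
c^{\beta_d}(t)=q+(t_0/t)^a\,(h+o(1)),\qquad t\to\infty.
\]
If $\Lambda=1$, there are an integer $k\ge3$ and $K_\star>0$ such that $c^{\beta_d}(t)=q+K_\star(\log t)^{-2/(k-2)}(h+o(1))$.
\end{thm}

To describe the approach to $\beta_d$ when $\Lambda<1$, put $\theta=1-\beta^2/\beta_d^2$ and $\ell_s=\lambda_sh_s/(1-q_s)$, and define
\begin{equation}\label{eq:scales}
\rho=\begin{cases}(|\theta|\,\ell\cdot q)^{1/2}&\text{if }q\ne0,\\ |\theta|\,\ell\cdot h&\text{if }q=0,\end{cases}\qquad\quad t_\beta=t_0\rho^{-1/a}.
\end{equation}
A \emph{profile} is a convex non-increasing function $g$ on $(0,\infty)$ with $u^ag(u)\to1$ as $u\to0$. Convergence of functions below is locally uniform on $(0,\infty)$. Our main result is the following.

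\begin{thm}\label{thm:disc}
Assume \eqref{C}, $q\ne0$ and $\Lambda<1$.
\begin{enumerate}
\item For each sign there is a unique profile $g_\pm$ with $(g*g)'=\Lambda g^2\pm1$, and
\[
\rho^{-1}\big(c^\beta(t_\beta u)-q\big)\longrightarrow g_\pm(u)\,h,
\]
with the sign $+$ as $\beta\downarrow\beta_d$ and the sign $-$ as $\beta\uparrow\beta_d$.
\item As $u\to\infty$, $g_+(u)\to(1-\Lambda)^{-1/2}$ and $g_-(u)\sim-Bu^b$, for some $B=B(\Lambda)>0$.
\item Let $t'_\beta=t_\beta(B\rho)^{-1/b}$. As $\beta\uparrow\beta_d$, $c^\beta(t_\beta'u)\to\Phi(u)$. Here $\Phi$ is the unique continuous non-increasing $[0,1]^\Sp$-valued solution of
\begin{equation}\label{eq:alpha}
\Phi_s(u)=\beta_d^2\Big((1-q_s)\xi_s(\Phi(u))-\int_0^u\xi_s(\Phi(u-v))\,d\Phi_s(v)\Big),\quad s\in\Sp,
\end{equation}
which satisfies the von Schweidler law $\Phi(u)=q-u^b(h+o(1))$ as $u\to0$.
\item Suppose that $0$ and $q$ are the only zeros of $V^{\beta_d}$ in $[0,1)^\Sp$. For $0<y<\max_sq_s$, let $T_\beta=\min\{t:\max_sc_s^\beta(t)\le y\}$. Then for some $K>0$, as $\beta\uparrow\beta_d$,
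\[
T_\beta\sim K(\beta_d-\beta)^{-\gamma},\qquad\gamma=\frac1{2a}+\frac1{2b}.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:cont}
Assume \eqref{C}, $q=0$ and $\Lambda<1$. There is a unique profile $g$ with $(g*g)'=\Lambda g^2-g$. It tends to $0$ at infinity, and $\rho^{-1}c^\beta(t_\beta u)\to g(u)h$ as $\beta\uparrow\beta_d$.
\end{thm}

Thus at a continuous transition the time scale diverges as $(\beta_d-\beta)^{-1/a}$. In this case \eqref{eq:M} is exactly the Hessian matrix of \cite{Subag}. If $\xi>0$ on $[0,1]^\Sp\setminus\{0\}$, its singularity gives $\beta_c\le\beta_d$ by \cite[Proposition 2]{Subag}, and so $\beta_d=\beta_c$. For example, $\xi(x)=x^2+\frac23\Lambda x^3$ has a continuous transition for every $\Lambda\in[0,1]$, so every exponent $a\in(0,\frac12]$ occurs. At $\Lambda=1$ the proof gives $c^{\beta_d}(t)\sim\frac{2\pi^2}{3}(\log t)^{-2}$.

For pure models the exponents depend neither on the degrees nor on the proportions $\lambda_s$.

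\begin{cor}\label{cor:pure}
Let $\xi(x)=\prod_sx_s^{p_s}$ with $p_s\ge1$ and $\sum_sp_s\ge3$. Then all the assumptions of Theorem \ref{thm:disc} hold, and
\[
\Lambda=\tfrac12,\qquad a\approx0.395,\qquad b=1,\qquad\gamma\approx1.765,\qquad\Phi_s(u)=q_se^{-h_su/q_s}.
\]
\end{cor}

In all these results $N\to\infty$ first. The statements about $g_+$ concern \eqref{eq:MCT}, and describe the Langevin dynamics whenever $\beta_d<\beta_c$. For $\Lambda=1$ we treat only $\beta=\beta_d$.

The formal derivations assume a power law and then find its exponent. The main difficulty is to show that the solution follows a power law at all, with a converging amplitude. We do not use Laplace transforms. Instead we exploit a comparison principle for \eqref{eq:MCT}, together with barriers and a sliding argument of the kind used for parabolic equations. The key step is the next proposition. It says that a bound by a power law at one scale persists, with an arbitrarily small loss, over an unbounded range of scales.

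\begin{prop}\label{prop:main}
Assume \eqref{C} and $\Lambda<1$. Let $f(u)=u^{-a}$, or let $q\ne0$ and $f(u)=-u^b$. For any $\delta\in(0,1)$ and $M\ge1$ there are $\eta,\epsilon\in(0,1)$ with the following property. Suppose that $\beta,\tau,\zeta>0$ and $L\ge1$ satisfy
\begin{equation}\label{eq:adm}
\rho/\epsilon\le\zeta|f(u)|\le\epsilon\qquad\text{for }u\in[1,L],
\end{equation}
and let $x(u)=\zeta^{-1}(c^\beta(\tau u)-q)$.
\begin{enumerate}
\item If $x\ge(f-\epsilon)h$ on $[\eta,1]$, then $x\ge(f-\delta|f|)h$ on $[1,L]$.
\item If $\tau\zeta\ge1/\epsilon$, $x\le(f+\epsilon)h$ on $[\eta,1]$ and $x(u)\le Mu^{-1/2}h$ on $(0,\eta]$, then $x\le(f+\delta|f|)h$ on $[1,L]$.
\end{enumerate}
\end{prop}

Section \ref{sec:main} derives the main results from Proposition \ref{prop:main}, which is proved in Section \ref{sec:prop}. Theorem \ref{thm:limit} is proved in Section \ref{sec:limit}.

\section{Proof of the main results assuming Proposition \ref{prop:main}}\label{sec:main}

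From Theorem \ref{thm:limit} we use here only that $c^\beta$ exists, is continuous in $\beta$, and is completely monotone. Since $\dot c_s(0)=-1$, each $c_s$ is then convex with $\dot c_s<0$. The functions $\xi_s(c)$ are also convex and non-increasing.

\subsection{A comparison principle}

Let $F,G$ be right-continuous non-increasing functions on $(0,\infty)$ which are continuous at $t$. Define the symmetric bilinear expression
\[
[F,G]_t=\iint_{u,v\le t<u+v}|dF(u)|\,|dG(v)|=\int_0^t\big(F(t-u)-F(t)\big)|dG(u)|.
\]
If $F(t)=G(t)$, then
\begin{equation}\label{eq:diff}
[F,F]_t-[G,G]_t=\int_0^t(F-G)(t-u)\,\big(|dF(u)|+|dG(u)|\big).
\end{equation}
If $F$ and $G$ are Lipschitz on $[t/2,t]$, splitting the double integral at $t/2$ gives
\begin{equation}\label{eq:split}
\begin{aligned}
[F,G]_t={}&\big(F(\tfrac t2)-F(t)\big)\big(G(\tfrac t2)-G(t)\big)+\int_0^{t/2}|F'(t-u)|\big(G(u)-G(\tfrac t2)\big)du\\
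&+\int_0^{t/2}|G'(t-u)|\big(F(u)-F(\tfrac t2)\big)du.
\end{aligned}
\end{equation}
We record three consequences of \eqref{eq:split} for functions integrable at $0$.
\begin{enumerate}
\item[(B1)] $[g,g]=g^2-(g*g)'$, because $(g*g)'(t)=g(t/2)^2+2\int_0^{t/2}g'(t-u)g(u)du$. By \eqref{eq:ab}, both power laws $f$ in Proposition \ref{prop:main} therefore satisfy $[f,f]=(1-\Lambda)f^2$.
\item[(B2)] If $F,G$ are convex and bounded below, then $[F,G]_t\to0$ as $t\to\infty$, because $tF'(t)$ and $tG'(t)$ tend to $0$.
\item[(B3)] If $F_n,G_n$ are convex and $|F_n(u)|+|G_n(u)|\le Cu^{-1/2}$ on a fixed interval $(0,u_0]$, then along a subsequence $F_n\to F$, $G_n\to G$ and $[F_n,G_n]_t\to[F,G]_t$ for all $t$. Indeed, by convexity the derivatives are locally bounded and converge almost everywhere, so dominated convergence applies.
\end{enumerate}

For non-increasing $F:(0,\infty)\to[0,1]^\Sp$, set
\[
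\A_s[F](t)=V_s^\beta(F(t))-\big[F_s,\beta^2\xi_s(F)\big]_t.
\]
Adding and subtracting $\xi_s(c(t))$ inside the integral, we see that \eqref{eq:MCT} reads $\dot c+\A[c]=0$. In the same way, \eqref{eq:alpha} reads $\A[\Phi]=0$ at $\beta=\beta_d$. Note that $\A$ commutes with dilations of time.

\begin{lem}\label{lem:comp}
If $F\ge G$ on $(0,t]$ and $F_s(t)=G_s(t)$, then, with $m=\beta^2\xi_s(G)$,
\[
\A_s[F](t)\le\A_s[G](t)-\int_0^t(F_s-G_s)(t-u)\,|dm(u)|.
\]
\end{lem}

\begin{proof}
Let $n=\beta^2\xi_s(F)\ge m$. The integral in the statement equals $[F_s,m]_t-[G_s,m]_t$. Moreover,
\[
[F_s,n]_t-[F_s,m]_t\ge-(n-m)(t)\int_0^t|dF_s|\ge-(n-m)(t)(1-F_s(t))=V_s^\beta(F(t))-V^\beta_s(G(t)).
\]
Combining the two gives the claim.
\end{proof}

We use the lemma as follows. Suppose that $F>c$ on $(0,t_1]$, and that $F$ is differentiable with $\dot F+\A[F]>0$ on $[t_1,t_2]$. Then $F>c$ on $[t_1,t_2]$. Otherwise, at the first time at which $F_s=c_s$ for some $s$, we would have $\dot F_s\le\dot c_s$ and $\A_s[F]\le\A_s[c]$, a contradiction. The same holds with the inequalities reversed.

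\begin{lem}\label{lem:max}
$c^\beta(\infty)$ is a zero of $V^\beta$, and $c^\beta(\infty)\ge x$ for any $x\in[0,1)^\Sp$ with $V^\beta(x)\le0$.
\end{lem}

\begin{proof}
The first claim follows from (B2). At a first time when $c_s=x_s$ for some $s$, Lemma \ref{lem:comp} would give $0<-\dot c_s=\A_s[c]\le V_s^\beta(x)\le0$.
\end{proof}

In particular $\beta_d<\infty$: for large $\beta$ we may take $x=\frac12$ on the variables of one monomial of $\xi$, and $x=0$ elsewhere. Also $\beta_d>0$, since $\xi_s(x)\le C\max_{s'}x_{s'}$ on $[0,1]^\Sp$.

\subsection{The critical point}

Write $V=V^{\beta_d}$, $A_{ss'}=\beta_d^2\partial_{s'}\xi_s(q)$ and $\kappa_s=h_s^2/(1-q_s)^2$. The normalization of $h$ is $\ell\cdot\kappa=1$.

\begin{lem}\label{lem:curve}
Assume \eqref{C}. The claims about $q$, $h$ and $\Lambda$ preceding \eqref{eq:ab} hold. The matrix $DV(q)$ has kernel $\R h$ and left kernel $\R\ell$, and
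\begin{equation}\label{eq:second}
h_s(Ah)_s=\kappa_s,\qquad\tfrac12\,\ell\cdot D^2V(q)[h,h]=1-\Lambda.
\end{equation}
Near $z=0$ there are analytic functions $Q(z)=q+zh+O(z^2)$ and $v(z)=(1-\Lambda)z^2+O(z^3)$ such that $V(Q(z))=v(z)\kappa$, and $v(z)>0$ for small $z>0$.
\end{lem}

\begin{proof}
If $q_s>0$ and $A_{s's}>0$, then $\xi_{s'}(q)>0$, and so $q_{s'}>0$. By \eqref{C}, $q=0$ or $q>0$. Since $V(q)=0$,
\[
DV(q)=\diag\big((1-q_s)^{-1}\big)(I-\tilde A),\qquad\tilde A=\diag\big((1-q_s)^2\big)A.
\]
Let $\varrho$ be the Perron eigenvalue of $\tilde A$ and let $h>0$ be its eigenvector. If $\varrho>1$, then $V(q+zh)<0$ for small $z>0$, contrary to Lemma \ref{lem:max}. Suppose that $\varrho<1$, so that $DV(q)$ is invertible. If $q>0$, the implicit function theorem gives a positive zero of $V^\beta$ for some $\beta<\beta_d$, which is impossible. If $q=0$, take non-trivial zeros of $V^{\beta_n}$ with $\beta_n\to\beta_d$. Their coordinates stay away from $1$, so they converge to $0$ by Lemma \ref{lem:max}. This contradicts the local uniqueness of the zero $0$. Hence $\varrho=1$.

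The matrix $DV(q)$ is the symmetric matrix \eqref{eq:M} multiplied on the left by $-\diag((1-q_s)/\lambda_s)$. This identifies the kernels. The first identity in \eqref{eq:second} is $\tilde Ah=h$. The second follows from
\[
\tfrac12D^2V_s(q)[h,h]=h_s(Ah)_s-\tfrac12(1-q_s)\beta_d^2\nabla^2\xi_s(q)[h,h].
\]
Since $\ell\cdot\kappa\ne0$ and $\ell\cdot h\ne0$, the implicit function theorem solves $V(Q)=v\kappa$, $\ell\cdot(Q-q)=z\,\ell\cdot h$ for $(Q,v)$. Differentiating at $z=0$ gives the expansions. Lemma \ref{lem:max} gives $v(z)>0$ for small $z>0$, and hence $\Lambda\le1$. Finally, if $q>0$ and $\Lambda=0$, then $\xi$ is quadratic. In that case $(\tilde Aq)_s=(1-q_s)q_s<q_s$ for all $s$, contradicting $\varrho=1$.
\end{proof}

Fix $z_0>0$ so small that $Q'\ge h/2$ and $Q\in[0,1)^\Sp$ on $[-z_0,z_0]$, or on $[0,z_0]$ if $q=0$. Extend $Q$ to $z>z_0$ by $Q_s(z)=\min\{1,Q_s(z_0)+h_s(z-z_0)\}$. Then $Q$ is Lipschitz and non-decreasing, and all its coordinates equal $1$ for large $z$. We will also use the identity
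\begin{equation}\label{eq:Vbeta}
V_s^\beta(x)=V_s(x)+\theta(1-x_s)\beta_d^2\xi_s(x).
\end{equation}

\begin{lem}\label{lem:compact}
Assume \eqref{C}. Let $\beta_n\to\beta_d$, $\zeta_n\to0$ and $\tau_n\zeta_n\to\infty$, where either $\beta_n\equiv\beta_d$, or $\zeta_n=\rho(\beta_n)$ and $\theta(\beta_n)$ has a fixed sign $\varsigma$. Suppose that $x_n(u)=\zeta_n^{-1}(c^{\beta_n}(\tau_nu)-q)$ has coordinates bounded by $Cu^{-1/2}$ in absolute value on some $(0,u_0]$. Then along a subsequence $x_n\to gh$, where $g$ is convex and non-increasing and
\begin{equation}\label{eq:g}
[g,g]=(1-\Lambda)g^2+P(g).
\end{equation}
Here $P=0$ in the first case. In the second case, $P=\varsigma$ if $q\ne0$, and $P(g)=\varsigma g$ if $q=0$.
\end{lem}

\begin{proof}
By (B3), applied also to $\zeta_n^{-1}\beta_n^2(\xi_s(c^{\beta_n}(\tau_nu))-\xi_s(q))$, we may assume that $x_n\to x$ and
\[
\zeta_n^{-2}\big[c_s^{\beta_n},\beta_n^2\xi_s(c^{\beta_n})\big]_{\tau_nu}\to[x_s,(Ax)_s]_u.
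\]
Also $\zeta_n^{-2}\dot c^{\beta_n}(\tau_nu)=\dot x_n(u)/(\tau_n\zeta_n)\to0$. Hence $\zeta_n^{-2}V_s^{\beta_n}(q+\zeta_nx_n(u))\to[x_s,(Ax)_s]_u$. By \eqref{eq:scales}, the last term of \eqref{eq:Vbeta} is $O(\zeta_n^2)$ at these points. It follows that $DV(q)x_n=O(\zeta_n)$, and so $x=gh$. Now take the scalar product with $\ell$. The linear term of $V$ drops out, and \eqref{eq:second} and \eqref{eq:scales} give \eqref{eq:g}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

Write $c=c^{\beta_d}$. Here $\rho=0$.

Suppose first that $\Lambda<1$, and let $f(u)=u^{-a}$. Then \eqref{eq:adm} holds for all $L$ once $\zeta\le\epsilon$. Apply Proposition \ref{prop:main} with $\delta=\frac12$ and $M=1$. The hypothesis of part (1) holds with $\tau=1$ and $\zeta$ small, because $c(1)>q$. The hypotheses of part (2) hold with $\zeta=\epsilon$ and $\tau$ large, because $x\le1/\zeta$ everywhere and $x\to0$ as $\tau\to\infty$. Thus
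\begin{equation}\label{eq:twosided}
C^{-1}t^{-a}h\le c(t)-q\quad(t\ge1),\qquad c(t)-q\le Ct^{-a}h\quad(t>0).
\end{equation}

Let $K=\limsup_{t\to\infty}t^a\,\ell\cdot(c(t)-q)/\ell\cdot h\in(0,\infty)$, and choose $\tau_n\to\infty$ along which this limit is attained. Apply Lemma \ref{lem:compact} with $\zeta_n=K\tau_n^{-a}$. The limit satisfies $g\le f$, $g(1)=f(1)$ and $[g,g]_1=[f,f]_1$. By \eqref{eq:diff}, $g=f$ on $(0,1]$.

Now fix any $\delta$, and take $M=\max\{1,C/K\}$. For large $n$ in the subsequence, both parts of Proposition \ref{prop:main} apply with $(\tau,\zeta)=(\tau_n,\zeta_n)$. They give $|c(t)-q-Kt^{-a}h|\le\delta Kt^{-a}h$ for all $t\ge\tau_n$. This proves the first claim, with $t_0=K^{1/a}$.

Suppose next that $\Lambda=1$. By Lemma \ref{lem:curve}, $v(z)\sim v_kz^k$ for some $k\ge3$ and $v_k>0$. Put $\nu=2/(k-2)$ and define $K_\star$ by $v_kK_\star^{k-2}=\pi^2\nu^2/6$. For $K>0$, let $\phi(u)=K(\log u)^{-\nu}$ for $u\ge u_1$, where $\phi(u_1)=z_0$. On $(0,u_1)$, let $\phi$ be a constant at least $z_0$. Set $F(t)=Q(\phi(t/\tau))$.

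Consider the double integral defining $[F_s,\beta_d^2\xi_s(F)]_{\tau u}$, with time measured in units of $\tau$. The region where one variable is at most $\sqrt u$ contributes $O(u^{-1/2})$. On the remaining region, the two measures have densities $(h_s+o(1))|\phi'|$ and $((Ah)_s+o(1))|\phi'|$. For $\sqrt u\le y\le u$ the ratio $y\phi'(y)/(u\phi'(u))$ is bounded, and it tends to $1$ when $y/u$ is fixed. Since $\iint_{y,y'\le1<y+y'}\frac{dy\,dy'}{yy'}=\frac{\pi^2}6$, dominated convergence gives
\[
\A_s[F](\tau u)=\kappa_s(\log u)^{-2\nu-2}\Big(v_kK^k-\frac{\pi^2}6\nu^2K^2+o(1)\Big),\qquad u\to\infty.
\]

If $K>K_\star$, choose the constant so that $F=1$ on $(0,\tau u_1)$. Then $\dot F+\A[F]>0$ on $[\tau u_2,\infty)$, for some $u_2$ and all $\tau\ge1$. Also $F>c$ on $(0,\tau u_2]$ for large $\tau$. Hence $F>c$ everywhere. If $K<K_\star$, choose the constant $z_0$. Then $\dot F+\A[F]<0$ on $[\tau u_2,\infty)$ for some $u_2$ and all $\tau>0$, and $F<c$ on $(0,\tau u_2]$ for small $\tau$. Hence $F<c$ everywhere. Letting $K\to K_\star$ completes the proof. \qed

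\subsection{Proof of Theorems \ref{thm:disc} and \ref{thm:cont}}

\emph{Step 1: times up to $t_\beta$.} Let $f(u)=u^{-a}$ and fix $\delta$. By Theorem \ref{thm:crit} and \eqref{eq:twosided}, for a suitable $M$, a large $\tau$ and $\zeta=(t_0/\tau)^a$, the hypotheses on $x$ in Proposition \ref{prop:main} hold at $\beta=\beta_d$ with $M/2$ and $\epsilon/2$ in place of $M$ and $\epsilon$. By continuity they hold for $\beta$ near $\beta_d$. Taking $L=(\epsilon\zeta/\rho)^{1/a}$, we obtain
\begin{equation}\label{eq:step1}
\big|c^\beta(t)-q-(t_0/t)^ah\big|\le\delta(t_0/t)^ah\qquad\text{for }\tau\le t\le\epsilon^{1/a}t_\beta.
\end{equation}
Using one value of $\delta$ and monotonicity in $t$, we get for $\beta$ near $\beta_d$ that
\begin{equation}\label{eq:crude}
c^\beta(t_\beta u)-q\le C_0\,\rho\max\{u^{-a},1\}\,h\qquad\text{for all }u>0.
\end{equation}
Since $t_\beta\rho\to\infty$, Lemma \ref{lem:compact} applies with $\tau_n=t_{\beta_n}$ and $\zeta_n=\rho(\beta_n)$. By \eqref{eq:step1}, each subsequential limit $g$ is a profile. By (B1), \eqref{eq:g} is the equation stated in the relevant theorem.

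Suppose that two profiles $g,\tilde g$ solve \eqref{eq:g}. For $K>1$, the function $\tilde g(\cdot/K)$ also solves it, and exceeds $g$ near $0$. At a first point where the two functions agree, the left-hand side of \eqref{eq:diff} would vanish by \eqref{eq:g}, while the right-hand side would be positive. Hence $\tilde g(\cdot/K)>g$ everywhere. Letting $K\downarrow1$ and exchanging the roles gives $g=\tilde g$. This proves the uniqueness and the convergence in Theorem \ref{thm:disc}(1) and in Theorem \ref{thm:cont}.

If $g$ is bounded below, then by (B2) its limit at infinity is a zero of the right-hand side of \eqref{eq:g}. In Theorem \ref{thm:cont} we have $g\ge0$, so the limit is $0$. For $g_+$, \eqref{eq:g} gives $(1-\Lambda)g_+^2\ge1$ everywhere, so $g_+$ stays positive and tends to $(1-\Lambda)^{-1/2}$. For $g_-$ the right-hand side has no zero, so $g_-\to-\infty$.

\emph{Step 2: bounds on $g_-$.} From now on $q\ne0$, $\beta\uparrow\beta_d$ and $f(u)=-u^b$. Apply Proposition \ref{prop:main} with $\delta=\frac12$, $M=\max\{1,C_0\}$ and an arbitrary fixed $L$.

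For part (1), take $\tau=t_\beta$ and $\zeta=K\rho$. Then $x\to K^{-1}g_-h$, and the hypothesis holds if $K$ is large. For part (2), take $\tau=Kt_\beta$ and $\zeta=\rho/\epsilon$. The bound on $(0,\eta]$ follows from \eqref{eq:crude}. The bound on $[\eta,1]$ holds for large $K$, because $x(u)\to\epsilon g_-(Ku)h$ and $g_-\to-\infty$. In both cases $K$ does not depend on $L$. Letting $\beta\uparrow\beta_d$ in the conclusions, we find that $-g_-(u)/u^b$ is bounded away from $0$ and $\infty$ for large $u$.

\emph{Step 3: times between $t_\beta$ and $t_\beta'$.} Let $B=\liminf_{u\to\infty}(-g_-(u)/u^b)$, attained along $u_n\to\infty$. By (B3), a subsequence of $g_-(u_nu)/(Bu_n^b)$ converges to a function $g$ with $[g,g]=(1-\Lambda)g^2$, $g\le f$ and $g(1)=f(1)$. By \eqref{eq:diff}, $g=f$ on $(0,1]$.

Fix any $\delta$, take $M=1$, and then fix a large $n$ in the subsequence. For $\beta$ near $\beta_d$, both parts of Proposition \ref{prop:main} apply with $\tau=u_nt_\beta$, $\zeta=Bu_n^b\rho$ and $L=(\epsilon/\zeta)^{1/b}$. Here the bound on $(0,\eta]$ again follows from \eqref{eq:crude}. We obtain
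\begin{equation}\label{eq:step3}
\big|c^\beta(t)-q+(t/t_\beta')^bh\big|\le\delta(t/t_\beta')^bh\qquad\text{for }u_nt_\beta\le t\le\epsilon^{1/b}t_\beta'.
\end{equation}
Taking $t=ut_\beta$ and letting $\beta\uparrow\beta_d$ gives $|g_-(u)+Bu^b|\le\delta Bu^b$ for $u\ge u_n$. This completes the proof of Theorem \ref{thm:disc}(2).

\emph{Step 4: times of order $t_\beta'$.} The functions $c^\beta(t_\beta'\,\cdot)$ are convex and bounded, and $\dot c^\beta(t_\beta'u)\to0$. By (B3) they have subsequential limits $\Phi$, and these solve $\A[\Phi]=0$. By \eqref{eq:step3}, $\Phi(u)=q-u^b(h+o(1))$ as $u\to0$.

Let $\tilde\Phi$ be another such solution and let $K>1$. Then $\tilde\Phi(\cdot/K)$ is a solution which exceeds $\Phi$ near $0$. Since $(Ah)_s>0$, the function $\xi_s(\Phi)$ is not constant near $0$. At a first time when two coordinates agree, the integral in Lemma \ref{lem:comp} would therefore be positive, which is impossible. As in Step 1, we conclude that $\tilde\Phi=\Phi$. This proves part (3).

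Each $\Phi_s$ is a non-constant limit of completely monotone functions, so it is strictly decreasing. By (B2), $\Phi(\infty)$ is a zero of $V$ different from $q$. Under the assumption of part (4) it equals $0$. Therefore $T_\beta/t_\beta'$ converges to the unique $u$ with $\max_s\Phi_s(u)=y$. Since $t_\beta'$ is a constant multiple of $\theta^{-\gamma}$, part (4) follows. \qed

\subsection{Proof of Corollary \ref{cor:pure}}

A zero of $V^\beta$ with one vanishing coordinate vanishes entirely. The positive zeros solve $x_s^2/(1-x_s)=p_sy/\lambda_s$ with $y=\beta^2\xi(x)$. They form a curve $x(y)$, $y>0$, along which
\[
\frac{d\log x_s}{d\log y}=w_s:=\frac{1-x_s}{2-x_s},\qquad\frac{d\log\beta^2}{d\log y}=1-\sum_sp_sw_s.
\]
The last expression increases strictly from $1-\frac12\sum_sp_s<0$ to $1$. Hence $\beta$ has a unique minimum along the curve. It is attained at $x=q$, where $\sum_sp_sw_s=1$. Thus $q>0$ is the only non-trivial zero of $V$, and \eqref{C} holds.

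Differentiating along the curve shows that $h$ is a multiple of $\hat h=(q_sw_s)_s$. Using $q_s=(1-2w_s)/(1-w_s)$, we compute
\[
\beta_d^2\nabla^3\xi(q)[\hat h,\hat h,\hat h]=y\Big(1-3\sum_sp_sw_s^2+2\sum_sp_sw_s^3\Big),\qquad
\sum_s\frac{\lambda_s\hat h_s^3}{(1-q_s)^3}=y\sum_sp_sw_s(1-w_s)(1-2w_s).
\]
The two expressions are equal, so $\Lambda=\frac12$ and $b=1$. For $\Phi_s(u)=q_se^{-w_su}$ we have $\beta_d^2\xi_s(\Phi(u))=\frac{q_s}{1-q_s}e^{-(1-w_s)u}$. Integrating, and using $q_sw_s=(1-q_s)(1-2w_s)$, verifies \eqref{eq:alpha}. The formula for $\Phi$ follows from uniqueness after a dilation. \qed

\section{Proof of Proposition \ref{prop:main}}\label{sec:prop}

We construct barriers by multiplying $f$ by a slowly varying factor. Let $e\in\{a,b\}$ satisfy $|uf'(u)|=e|f(u)|$, put $\nu=\frac12\min\{e,1\}$, and define
\[
w(u)=2-(1+u)^{-\nu}+(u/L)^\nu,\qquad\omega(u)=u^{-\nu}+(u/L)^\nu.
\]
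On $(0,L]$, $w$ is increasing, $1\le w\le3$ and $uw'(u)\le1$. Let $\delta_1\le\delta/6$ be small in terms of $e$, and let $\eta\in(0,\frac14)$. Define $\phi_\pm$ on $(0,L]$ by
\[
\phi_\pm=f\pm\delta_1w|f|\quad\text{on }[\eta,L],\qquad\phi_+(u)=3Mu^{-1/2},\quad\phi_-(u)=\phi_-(\eta)\quad\text{on }(0,\eta).
\]
Both functions are non-increasing. On $(0,\eta)$ we have $|\phi_\pm(u)|+|f(u)|\le CMu^{-1/2}$. For $u\in[1,L]$,
\begin{equation}\label{eq:reg}
|\phi_\pm|+u|\phi_\pm'|\le C|f(u)|\quad\text{on }[u/2,u],\qquad u|f(u)|\ge u^{1/2}.
\end{equation}
In this section $C$ and $c_1$ depend only on the model, and constants with the subscript $M$ may also depend on $M$. In particular, none of them depends on $L$.

We need two lemmas. The first shows that $\phi_\pm$ are strict barriers for the scalar equation.

\begin{lem}\label{lem:slack}
If $\eta$ is small in terms of $\delta_1$ and $M$, then for $u\in[1,L]$,
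\[
\pm\big((1-\Lambda)\phi_\pm(u)^2-[\phi_\pm,\phi_\pm]_u\big)\ge c_1\delta_1f(u)^2\omega(u).
\]
\end{lem}

The second compares the full equation with the scalar one.

\begin{lem}\label{lem:error}
Assume \eqref{eq:adm} with $\epsilon$ small. Let $\phi=\phi_\pm$ and $F(t)=Q(\zeta\phi(t/\tau))$. For $u\in[1,L]$,
\[
\Big|\A_s[F](\tau u)-\kappa_s\zeta^2\big((1-\Lambda)\phi(u)^2-[\phi,\phi]_u\big)\Big|\le C_M\sqrt\epsilon\,\zeta^2f(u)^2\omega(u).
\]
\end{lem}

We first deduce the proposition. Fix $\eta$ as in Lemma \ref{lem:slack}, and write $F_\pm$ for the functions of Lemma \ref{lem:error}. We have $\dot F_-\le0$. If $\tau\zeta\ge1/\epsilon$, then \eqref{eq:reg} gives
\[
|\dot F_+(\tau u)|\le\frac{C\zeta|f(u)|}{\tau u}\le C\epsilon\,\zeta^2f(u)^2\omega(u).
\]
For small $\epsilon$, the two lemmas therefore give $\pm(\dot F_\pm+\A[F_\pm])>0$ on $[\tau,\tau L]$.

Next we check the ordering on $(0,\tau]$. On $[\eta,1]$, $|f|$ is bounded away from $0$ and $\infty$, and $Q(\zeta\phi_\pm)=q+\zeta\phi_\pm h+O(\zeta^2/\eta)$ with $\zeta\le\epsilon$. For small $\epsilon$, the hypothesis of part (1) thus gives $F_-<c^\beta$ on $[\tau\eta,\tau]$. This extends to $(0,\tau\eta)$, where $F_-$ is constant. Likewise, the hypotheses of part (2) give $F_+>c^\beta$ on $[\tau\eta,\tau]$. They give it on $(0,\tau\eta)$ because $c^\beta<1$ there and $Q_s(z)\ge\min\{1,q_s+h_sz/2\}$ for $z\ge0$.

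By the comparison principle, $F_-<c^\beta$, respectively $c^\beta<F_+$, on $[\tau,\tau L]$. On $[1,L]$ we have $|\phi_\pm-f|\le\frac\delta2|f|$ and $Q(\zeta\phi_\pm)=q+\zeta\phi_\pm h+O(\epsilon\zeta|f|)$. This proves Proposition \ref{prop:main}, given the two lemmas.

\subsection{Proof of Lemma \ref{lem:slack}}

Fix $u$ and write $\phi=\phi_\pm$. The function $\tilde f=f\pm\delta_1w(u)|f|$ is a positive multiple of $f$ with $\tilde f(u)=\phi(u)$. By (B1) and \eqref{eq:diff},
\[
(1-\Lambda)\phi(u)^2-[\phi,\phi]_u=\int_0^u(\tilde f-\phi)(u-v)\,\big(|d\tilde f(v)|+|d\phi(v)|\big).
\]
For $y\in[\eta,u]$,
\[
\pm(\tilde f-\phi)(y)=\delta_1|f(y)|\big(w(u)-w(y)\big)\ge0.
\]
For $y\in[u/2,2u/3]$, the difference $w(u)-w(y)$ is at least a constant multiple of $\omega(u)$. Hence, after multiplication by the sign $\pm$, the range $v\le u-\eta$ contributes at least $2c_1\delta_1f(u)^2\omega(u)$, for some $c_1>0$. By \eqref{eq:reg}, the range $v>u-\eta$ contributes in absolute value at most
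\[
\frac{C|f(u)|}u\int_0^\eta My^{-1/2}dy\le CM\sqrt\eta\,f(u)^2\omega(u).
\]
The lemma follows for small $\eta$. \qed

\subsection{Proof of Lemma \ref{lem:error}}

Put $z=\zeta|f(u)|$, so that $\rho\le z\le\epsilon$. The last term of \eqref{eq:Vbeta} at $F(\tau u)$ is $O(\rho^2)$ if $q\ne0$, and $O(\rho z)$ if $q=0$. By Lemma \ref{lem:curve},
\[
V_s^\beta(F(\tau u))=\kappa_s(1-\Lambda)\zeta^2\phi(u)^2+O(z^3+\rho z).
\]
For almost every $y$ in the domain of $Q$,
\[
Q_s'(y)=h_s+O(|y|^{1/2}),\qquad(\beta^2\xi_s\circ Q)'(y)=(Ah)_s+O(|y|^{1/2}+\rho),
\]
and both derivatives are bounded. Let $\psi=\operatorname{sign}(\phi)|\phi|^{3/2}$. Inserting these estimates in the double integral and using \eqref{eq:second}, we get
\[
\big[F_s,\beta^2\xi_s(F)\big]_{\tau u}=\kappa_s\zeta^2[\phi,\phi]_u+O\big(\zeta^{5/2}[\psi,\phi]_u+\rho\zeta^2[\phi,\phi]_u\big).
\]
Since $a\le\frac12$, for $j\in\{1,\frac32\}$ we have $\int_0^u|\phi|^j\le C_Mu|f(u)|^j$. By \eqref{eq:split} and \eqref{eq:reg}, it follows that $[\phi,\phi]_u\le C_Mf(u)^2$ and $[\psi,\phi]_u\le C_M|f(u)|^{5/2}$. The total error is therefore at most $C_Mz^2(z^{1/2}+\rho/z)$.

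Finally we use \eqref{eq:adm} at $u=1$ and $u=L$. If $f=u^{-a}$, then $z\le\epsilon u^{-a}$ and $\rho/z\le\epsilon(u/L)^a$. If $f=-u^b$, then $z\le\epsilon(u/L)^b$ and $\rho/z\le\epsilon u^{-b}$. In both cases $z^{1/2}+\rho/z\le\sqrt\epsilon\,\omega(u)$. \qed

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

We use the planting method, as in \cite{AC}. Let $\Q$ be the law under which $(H_N,\bs_0)$ has density $e^{\beta H_N(\bs_0)}/\E Z_{N,\beta}$ with respect to the product of the law of $H_N$ and $d\bs$, after which the dynamics is run. Under $\Q$, the process is still stationary and reversible given $H_N$. Moreover $\bs_0$ is uniform and
\[
H_N=\tilde H_N+N\beta\,\xi(R(\cdot,\bs_0)),
\]
where $\tilde H_N$ is a copy of the original Hamiltonian independent of $\bs_0$. We say that an event is \emph{very likely} if its probability is at least $1-e^{-N/C}$ for some $C$ and all large $N$.

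\begin{lem}\label{lem:planted}
For any $\beta$ there is a solution $c$ of \eqref{eq:MCT} such that, for all $T,\epsilon>0$, the event $\max_s\sup_{t\le T}|R_s(\bs_0,\bs_t)-c_s(t)|\le\epsilon$ is very likely under $\Q$.
\end{lem}

We first deduce the theorem. By the spectral theorem, $\E_\Q R_s(\bs_0,\bs_t)$ is completely monotone in $t$, and hence so is its limit $c_s$. With $r=-\dot c$, \eqref{eq:MCT} is the Volterra system $r_s=c_s-\beta^2\xi_s(c)*r_s$, $c_s=1-\int_0^tr_s$. Uniqueness and continuity in $\beta$ follow from Gronwall's inequality. Lemma \ref{lem:max} now applies and identifies $c(\infty)$.

The original law has density $\E Z_{N,\beta}/Z_{N,\beta}$ with respect to $\Q$. If $\beta\le\beta_c$, Gaussian concentration of $F_{N,\beta}$ shows that for any $\epsilon>0$ this density is at most $e^{\epsilon N}$, with probability tending to $1$ under the original law. The convergence in the theorem therefore follows from Lemma \ref{lem:planted}.

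It remains to show that $\beta_d\le\beta_c$. Let $D_N(\beta)=\E_\Q F_{N,\beta}-\frac12\beta^2\xi(1)$. Then $ND_N$ is the relative entropy between the two laws of $H_N$. Under $\Q$, $\bs_0$ is a Gibbs sample. Gaussian integration by parts therefore gives $D_N'(\beta)=\beta\,\E_\Q\langle\xi(R(\bs,\bs'))\rangle$, where $\langle\cdot\rangle$ averages two independent Gibbs samples. The kernel $\xi(R(\bs,\bs'))$ is a sum of terms $\varphi(\bs)\varphi(\bs')$, and reversibility gives $\langle\varphi\,e^{t\mathcal L}\varphi\rangle\ge\langle\varphi\rangle^2$. Hence, for every $t$,
\[
0\le D_N'(\beta)\le\beta\,\E_\Q\xi(R(\bs_0,\bs_t))\longrightarrow\beta\,\xi(c^\beta(t)).
\]
For $\beta<\beta_d$ we have $c^\beta(\infty)=0$, so $D_N(\beta_d)\to0$ by bounded convergence. Since $F_{N,\beta}$ is sub-Gaussian with variance proxy $\beta^2\xi(1)/N$, the entropy inequality gives $\E_\Q F_{N,\beta}-\E F_{N,\beta}\le(2\beta^2\xi(1)D_N(\beta))^{1/2}$. Thus $\E F_{N,\beta_d}\to\frac12\beta_d^2\xi(1)$, as required.

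\subsection{A deterministic model of the Hamiltonian}

The construction below is a tensor version of the tridiagonalization of Gaussian matrices \cite{Trotter}. It is closely related to the tree expansions of iterative algorithms in \cite{JP}.

Assign a species to each $i\in\mathbb N$, using every species infinitely often. This gives a decomposition $\ell^2(\mathbb N)=\bigoplus_s\mathcal H_s$ with basis $(e_i)$. Put $R_s(x,x')=x_s\cdot x_s'$, and expand in multi-indices $\alpha$:
\[
\xi(R(x,x'))=\sum_\alpha a_\alpha^2x^\alpha x'^\alpha,\qquad\xi_s(R(x,x'))=\sum_\alpha a_{s,\alpha}^2x^\alpha x'^\alpha.
\]
If $j$ has species $s$ and is not in the support of $\alpha$, then $a_{\alpha+e_j}^2=\lambda_sa_{s,\alpha}^2$. Assign to the pairs $(s,\alpha)$ with $a_{s,\alpha}\ne0$ distinct indices $j(s,\alpha)$ of species $s$, each larger than the support of $\alpha$. Do this so that infinitely many indices of each species remain unused, and call those indices \emph{free}. Define
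\[
Y_s(x)=\sum_\alpha a_{s,\alpha}x^\alpha e_{j(s,\alpha)},\qquad\mathsf H(x)=\sum_s\lambda_s\,x_s\cdot Y_s(x),\qquad U_s(x)=\lambda_s^{-1}\nabla_s\mathsf H(x).
\]
These are continuous polynomials on $\ell^2(\mathbb N)$, and $Y_s(x)\cdot Y_s(x')=\xi_s(R(x,x'))$. We have $U(x)=Y(x)+K(x)x$, where
\[
(K(x)w)_s=\lambda_s^{-1}\nabla_{x_s}\sum_{s'}\lambda_{s'}\,w_{s'}\cdot Y_{s'}(x).
\]
The linear map $K(x)$ vanishes on vectors supported on free indices. Moreover,
\begin{equation}\label{eq:K}
w_{s'}=\vartheta_{s'}Y_{s'}(x')\ \ \forall s'\quad\Longrightarrow\quad(K(x)w)_s=\sum_{s'}\vartheta_{s'}\,\partial_{s'}\xi_s(R(x,x'))\,x_s'.
\end{equation}

In $\R^N$ we use the coordinates $y_s=(\sigma_i)_{i\in I_s}/\sqrt{N_s}$, and we set $U_{N,s}=N_s^{-1}\nabla_{y_s}\tilde H_N$. For each free $i$ of species $s$, let $z_i\in\R^{I_s}$ be an independent centered Gaussian vector with covariance $N_s^{-1}I$.

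\begin{lem}\label{lem:tri}
For each $n$ there are $k\ge n$ and a random species-preserving linear isometry $\iota:\R^k\to\R^N$ such that the following is very likely, for any $\epsilon,C>0$. We have $\|\iota e_i-z_i\|\le\epsilon$ for all free $i\le n$, and $\|U_N(\iota x)-\iota U(x)\|\le\epsilon$ for all $x\in\R^n$ with $\|x\|\le C$.
\end{lem}

\begin{proof}
Choose $k\ge n$ larger than all $j(s,\alpha)$ with $\alpha$ supported in $\{1,\dots,n\}$. Then $U$ maps $\R^n$ into $\R^k$. In any fixed orthonormal basis adapted to the species, $\tilde H_N=\sqrt N\sum_\alpha g_\alpha a_\alpha y^\alpha$ with independent standard Gaussian $g_\alpha$.

We choose the basis vectors $\iota e_1,\dots,\iota e_k$ one at a time, each time rotating only the vectors not yet chosen. If $j$ is free, $\iota e_j$ is the normalized component of $z_j$ orthogonal to the earlier vectors. If $j=j(s,\alpha)$, we reveal the vector $(g_{\alpha+e_i})_i$, where $i$ runs over the remaining basis vectors of species $s$, and we let $\iota e_j$ be its direction.

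In each revealed multi-index $\alpha+e_i$, the largest index is $i$. So different steps reveal disjoint sets of coefficients. The space of polynomials revealed at any step is invariant under the rotations made from that step on. By rotation invariance, the unrevealed coefficients remain independent standard Gaussians.

In the final basis, for $j=j(s,\alpha)\le k$, the coefficient $g_{\alpha+e_j}$ is a chi variable with $N_s-O(1)$ degrees of freedom, and $g_{\alpha+e_i}=0$ for all later $i$ of species $s$. Hence $U_N(\iota x)\in\iota\R^k$ for $x\in\R^n$. It is very likely that each of the finitely many coefficients of $N^{-1}\tilde H_N\circ\iota$ is as close as we wish to the corresponding coefficient of $\mathsf H$. The claim about $z_i$ holds because $z_i$ is independent of the vectors chosen before it.
\end{proof}

\subsection{Proof of Lemma \ref{lem:planted}}

In the coordinates $y$, the dynamics under $\Q$ is
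\[
dy_s=\big(b_{N,s}(y)-(1-N_s^{-1}+b_{N,s}(y)\cdot y_s)\,y_s\big)dt+dM_s,\qquad dM_s=\sqrt{2/N_s}\,(I-y_sy_s^{\mathsf T})\,dB_s,
\]
where $B$ is a Brownian motion and
\[
b_{N,s}(y)=\beta U_{N,s}(y)+\beta^2\tfrac N{N_s}\partial_s\xi(R(y,y(0)))\,y_s(0).
\]
Realize $y_s(0)$ as one of the $z_i$, normalized. Realize $B_s/\sqrt{N_s}$ by L\'evy's expansion in integrated Haar functions, with other vectors $z_i$ as coefficients. Replacing each $z_i$ by $e_i$ gives a unit vector $x_s(0)$ and a path $W_s(t)$ in $\mathcal H_s$. They are supported on disjoint sets of free indices, and $W_s(t)\cdot W_s(u)=t\wedge u$. Let $x(t)$ be the maximal solution of the deterministic equation
\begin{equation}\label{eq:flow}
dx_s=\big(b_s(x)-(1+b_s(x)\cdot x_s)\,x_s\big)dt+\sqrt2\,dW_s,\qquad b_s(x)=\beta U_s(x)+\beta^2\xi_s(R(x,x(0)))\,x_s(0).
\end{equation}

Fix $T$ in its interval of existence and $\epsilon>0$. Since $x([0,T])$ is compact, the projection $\Pi_nx$ on the first $n$ coordinates solves the integral form of \eqref{eq:flow} up to an error $\epsilon$, for large $n$. The following events are very likely.
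\begin{itemize}
\item On a given ball, $U_N$ is bounded and Lipschitz with a constant independent of $N$. This is the usual net bound on the operator norm of a Gaussian tensor.
\item On $[0,T]$, $B_s/\sqrt{N_s}$ is within $\epsilon$ of a fixed, sufficiently fine truncation of its L\'evy expansion. This follows from Gaussian concentration.
\item On $[0,T]$, $\|M_s-\sqrt{2/N_s}B_s\|\le\epsilon$. The difference is a continuous martingale of total quadratic variation $2T/N_s$, so the dimension-free bound of \cite{KS} applies.
\end{itemize}
By Lemma \ref{lem:tri} and Gronwall's inequality, it is then very likely that $y$, $M$ and $b_N(y)$ are within $C_T\epsilon$ of $\iota\Pi_nx$, $\sqrt2\,\iota\Pi_nW$ and $\iota b(\Pi_nx)$ on $[0,T]$. In particular $\|x_s(t)\|=1$, so the solution is global. It also follows that scalar products between these processes converge to their counterparts in $\ell^2(\mathbb N)$, and that deviations are exponentially unlikely.

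By stationarity, $R(x(t),x(u))=c(|t-u|)$ for a continuous function $c$, and $1+b_s(x(t))\cdot x_s(t)$ is a constant $\mu_s$. Put $m_s=\beta^2\xi_s(c)$. Evaluating at $t=0$ gives $\mu_s=1+m_s(0)$. It remains to show that $c$ solves \eqref{eq:MCT}.

Let $r$ solve
\begin{equation}\label{eq:r}
\dot r_s=-\mu_sr_s+\Sigma_s*r_s,\qquad r_s(0)=1,\qquad\Sigma_s(t)=\beta^2\sum_{s'}\partial_{s'}\xi_s(c(t))\,r_{s'}(t).
\end{equation}
The solution is global: once it is known on $[0,T]$, the equation on $[T,2T]$ is linear. Let $\chi_s$ solve $\dot\chi_s=-\mu_s\chi_s+\Sigma_s*\chi_s+m_s$ with $\chi_s(0)=1$, and set
\[
\tilde x_s(t)=\chi_s(t)x_s(0)+\int_0^tr_s(t-u)\big(\beta Y_s(x(u))\,du+\sqrt2\,dW_s(u)\big).
\]
By \eqref{eq:K}, $\beta(K(x(t))\tilde x(t))_s=(\Sigma_s*x_s)(t)$. Differentiating $\tilde x$ and subtracting from \eqref{eq:flow}, we see that $d=x-\tilde x$ solves the linear equation
\[
\dot d_s=-\mu_sd_s+\beta(K(x)d)_s+\Sigma_s*d_s,\qquad d(0)=0.
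\]
Hence $x=\tilde x$. In particular, $\sqrt2\,x_s(t)\cdot W_s(v)=2\int_0^vr_s(t-u)du$ for $v\le t$.

On the other hand, let $c_{N,s}(t)=\E_\Q\,y_s(0)\cdot y_s(t)$. We have $M_s(v)=y_s(v)-y_s(0)-\int_0^v\mathcal Ly_s(u)du$. By reversibility, $\E_\Q\,y_s(t)\cdot\mathcal Ly_s(u)=\dot c_{N,s}(t-u)$ for $u<t$. Therefore
\[
\E_\Q\,y_s(t)\cdot M_s(v)=2\big(c_{N,s}(t-v)-c_{N,s}(t)\big).
\]
Since $M_s(v)$ is bounded in $L^2$, we may let $N\to\infty$. This gives $r=-\dot c$, and so $\Sigma_s=-\dot m_s$. Now \eqref{eq:r} and $\mu_s=1+m_s(0)$ imply that $\frac d{dt}(r_s+m_s*r_s)=-r_s=\dot c_s$. Integrating from $0$ gives $r_s+m_s*r_s=c_s$, which is \eqref{eq:MCT}. \qed

\end{document}
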